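# Simultaneous planarity of two graphs is decidable in cubic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simultaneous Embedding with Fixed Edges (SEFE) asks whether given graphs have planar drawings that coincide on their shared subgraph. It has been known since 2006 to be NP-complete for three graphs, while the case of two graphs has remained open. We give a deterministic O(n³) algorithm for two graphs, with no assumption on the shared graph. The algorithm isolates the bridges of a shared block behind star-shaped placeholders and solves them separately. The main step is to prove that arbitrary solutions for the bridges can be recombined, subject only to conditions on pairs of bridges.

## 1. Introduction

Let G₁ and G₂ be simple graphs with n vertices in total. SEFE asks whether they have crossing-free drawings in which every vertex and edge of the *shared graph* G₁ ∩ G₂ is drawn identically. An edge belonging only to G₁ may cross an edge belonging only to G₂.

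By Jünger and Schulz [19], this amounts to finding planar embeddings of G₁ and G₂ that agree on the shared graph. They must agree on the cyclic order of edges at each vertex, and on the relative positions of the components.

**Previous results.** SEFE is NP-complete for three graphs (Gassner et al. [17]), even if all pairs share the same subgraph (Schaefer [21]). For two graphs, the main known tractable cases are the following.

| Restriction | Time | Source |
|---|---|---|
| Shared graph biconnected | O(n) | Angelini et al. [3]; Haeupler, Jampani and Lubiw [18] |
| Shared graph a union of disjoint cycles | O(n) | Bläsius and Rutter [7] |
| Each shared component biconnected or subcubic | polynomial | Schaefer [21] |
| Degree-three restrictions at P-nodes and cutvertices | O(n³) | Bläsius, Karrer and Rutter [6] |
| Shared graph connected | O(n¹⁶) | Fulek and Tóth [16], via [2] |
| Shared graph connected | O(n²) | Bläsius, Fink and Rutter [5] |
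| Shared graph connected, maximum degree Δ | O(nΔ) | Fink and Rutter [14] |

Parameterized algorithms appear in [11, 13]. The general two-graph problem is stated as open in [6, 13], and again in October 2026 by Depian et al. [11]. The difficulty is to control relative positions together with the edge orders at cutvertices of high degree.

**New result.**

> **Theorem 1.** SEFE for two arbitrary graphs with n vertices in total can be decided deterministically in O(n³) time.

**Approach.** Our star placeholders resemble those of Fink and Rutter [14]. They cut a part out of a graph and represent the other side of the cut by a star whose cyclic order is fixed up to reversal. They modify the isolated part, and later reintegrate it by expanding the star's centre. They use this to update SPQR-trees. We use similar stars, though not the data structure, to remove all cycles from the shared graph.

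We replace a shared block by one star for each of its bridges in the union graph. Repeating this leaves instances whose shared graph is a forest, where relative positions play no role.

Reintegration is the hard part. Several bridges may lie in one face of the block, and their shared edges may be forced to interleave at a vertex. Sections 3 and 4 show that only pairs of bridges matter, and that the compatibility of a pair does not depend on the solutions chosen for them. Sections 5 to 7 turn this into an algorithm.

**Other ideas used.** Conflicts between bridges go back to Auslander and Parter [4]. Bridges in the union graph, and their analysis by SPQR-trees, appear in [6]; see also [3]. The induction in Section 3 adapts the *derivative* from the theory of weak embeddings, introduced by Minc [20] and developed in [22, 15]; related expansions appear in [10, 1]. Our Theorem 5 is close in spirit to the Hanani–Tutte theorem of Fulek and Kynčl [15], but we prove it directly.

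Besides elementary plane topology, we use three published tools: linear-time planarity testing [8], SPQR-trees [9, 12], and the Synchronized Planarity algorithm [5].

## 2. Preliminaries

Drawings are piecewise linear and lie on the oriented sphere. The *rotation* of a vertex is the counterclockwise cyclic order of its edges. A block of a graph is *cyclic* if it contains a cycle.

Two disjoint subsets X, Y of a cyclically ordered set *cross* if some x, x′ ∈ X and y, y′ ∈ Y occur in the order x, y, x′, y′. Connected graphs drawn disjointly in a disk meet its boundary in sets that do not cross.

### Instances

An *instance* is a simple graph H in which every edge is *shared*, *1-private* or *2-private*. Let H₀ be the spanning subgraph of shared edges. For i = 1, 2, let Hᵢ consist of H₀ and the i-private edges. We use the same subscripts for subgraphs of H.

Some vertices may be declared *rigid*, and each of these has a prescribed cyclic order of its edges. We require that **every edge at a rigid vertex is shared and lies on no cycle of H₀**.

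A *solution* is a pair of crossing-free drawings of H₁ and H₂ that coincide on H₀ and give each rigid vertex its prescribed rotation or the reverse. Different rigid vertices may be reversed independently. Mirror images of solutions are solutions.

SEFE is the case H = G₁ ∪ G₂ without rigid vertices. Indeed, a vertex of just one input graph can be added to the other as an isolated vertex without changing the answer.

### Two ways to expand a star

Let z be a rigid vertex in a solution. Nothing crosses its edges. So its star lies in a thin closed disk N(z) that meets the rest of both drawings only in the neighbours of z. These lie on the boundary of N(z) in the prescribed order or its reverse. We can therefore replace the star by any pair of drawings in a disk that has these boundary vertices in this order.

The second kind of expansion concerns a single drawing.

**Lemma 2.** Let finitely many points on the boundary of a disk D be partitioned into pairwise noncrossing classes. For each class X, let a graph K_X be drawn without crossings in a disk. Suppose it meets the boundary exactly in leaves labelled by X, in the same cyclic order as on D. Then all the K_X can be drawn disjointly in D, with unchanged rotations and with each labelled leaf at its point.

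*Proof.* Join each class to a new centre by a star. As the classes do not cross, the stars can be drawn disjointly. Replace a small disk around each centre by an orientation-preserving copy of the disk containing K_X. ∎

Further plane graphs without boundary points can be added in small empty disks.

### Shared forests

**Lemma 3.** Suppose that crossing-free drawings of H₁ and H₂ induce the same rotations on H₀ and respect the rigid vertices.

1. If H₀ is a forest, then H has a solution.
2. Suppose H₀ has exactly one cycle C, and both drawings lie in a disk whose boundary is C, traversed counterclockwise. Then H has a solution in that disk.

*Proof.* A thin neighbourhood of a drawing of H₀ consists of disjoint disks, together with an annulus along C in case 2. Equal rotations give an orientation-preserving homeomorphism between the two neighbourhoods that carries one drawing of H₀ to the other. Their complements are connected planar surfaces with equally many boundary curves, so the homeomorphism extends over them. Apply it to the drawing of H₂. ∎

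An input of *Synchronized Planarity* is a loopless multigraph with two kinds of constraints, each vertex occurring in at most one constraint.

- A *pipe* consists of two vertices and a bijection between their edges. It requires their rotations to be opposite under the bijection.
- A *Q-constraint* is a set of vertices with reference rotations. It requires that all of them have the reference rotation or all have its reverse.

For a graph with m edges, the existence of a planar embedding satisfying all constraints can be decided in O(m²) time [5]. The next lemma is essentially the SEFE reduction of [5].

**Lemma 4.** A connected instance with m edges whose shared graph is a forest can be decided in O(m²) time.

*Proof.* Take disjoint copies of H₁ and H₂, and write v¹, v² for the copies of a vertex v. For rigid v, impose a Q-constraint on {v¹, v²}, with the prescribed order at v¹ and its reverse at v².

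For every other vertex v that has a shared edge, add vertices a_v and b_v, joined by one parallel edge for each shared edge at v. Add a pendant edge at a_v for each 1-private edge at v, and one at b_v for each 2-private edge at v. Add the pipes (v¹, a_v) and (v², b_v).

The parallel edges have opposite orders at a_v and b_v, and the pendant edges can be placed anywhere. So this gadget says exactly that the shared edges have opposite orders at v¹ and v². Mirror the embedding of H₂ and apply Lemma 3. ∎

## 3. A gluing theorem

A *system* Ω is a finite set of *points* with the following structure.

- The points are partitioned into *ports*. The ports are partitioned into *rings*, and the ports of each ring are cyclically ordered.
- The points are also partitioned into *cells*. Each cell lies within one ring.
- Some ports are matched in disjoint pairs {p, p\*}, with mutually inverse bijections x ↦ x\* between p and p\*. Every unmatched port has exactly one point.
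- The points are coloured. Every cell is monochromatic, and x and x\* have the same colour.

An *ordering* consists of a linear order on each port such that, on matched ports, x < y if and only if y\* < x\*. Concatenating the ports gives a cyclic order on the points of each ring, and hence on each cell. An ordering is a *layout* if no two cells of a ring cross.

For a set I of colours, Ω_I is the system obtained by keeping only the points with colours in I.

One may picture the rings as disks, the matched ports as the ends of bands, and the cells as vertices of a graph whose edges run through the bands.

**Theorem 5.** Suppose that a layout λ_c of Ω_c is given for every colour c, and that Ω_{c,d} has some layout for every two colours c, d. Then Ω has a layout in which every cell of colour c has the same cyclic order as in λ_c.

The layouts for pairs of colours need not be related to the λ_c or to one another.

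*Proof.* We use induction on

Φ(Ω) = Σ_p (|p| − 1),

where the sum is over all ports. We first match each unmatched port with a new one-point port forming its own ring. This changes neither Φ nor the problem, so we may assume that all ports are matched.

### Step 1: a local description of layouts

A *piece* is a nonempty set X ∩ p, where X is a cell and p a port. It is *free* if X ⊆ p, and *anchored* otherwise.

Number the other ports of the ring of p as 1, 2, …, in cyclic order starting after p. For an anchored piece P = X ∩ p, let lo(P) and hi(P) be the least and greatest numbers of ports that X meets. The *weight* of P is w(P) = lo(P) + hi(P). Weights always refer to the full system Ω.

Two distinct cells are *parallel* if each meets exactly two ports, and these are the same two ports.

Consider three conditions on an ordering.

- **(L)** Within a port, no two pieces cross, and no point of an anchored piece lies between two points of another piece.

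Under (L), the anchored pieces of a port span disjoint intervals, so they are linearly ordered.

- **(W)** If P and Q are anchored pieces of one port and w(P) > w(Q), then P < Q.
- **(M)** If X and Y are parallel with ports p and q, then X ∩ p < Y ∩ p if and only if Y ∩ q < X ∩ q.

**Claim A.**

1. Every layout of any Ω_I satisfies (L), (W) and (M).
2. Two distinct anchored pieces of a port have equal weight if and only if their cells are parallel.
3. Every ordering of Ω that satisfies (L), (W) and (M) is a layout.

*Proof.* Consider a layout. Its pieces do not cross. Suppose that a point of an anchored piece X ∩ p lay between two points of another piece Y ∩ p. Together with a point of X outside p, this would make X and Y cross. So (L) holds.

Let P = X ∩ p and Q = Y ∩ p be anchored, with P < Q, and read the ring starting at p. As X and Y do not cross, all of Y ∖ p precedes all of X ∖ p. This proves (M), and it gives

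lo(Q) ≤ hi(Q) ≤ lo(P) ≤ hi(P).

So w(Q) ≤ w(P), with equality only if X and Y are parallel. This proves (W). It also proves statement 2, since by hypothesis any two cells occur together in some layout, and parallel cells clearly give equal weights.

For statement 3, take two cells X and Y of one ring. If one of them lies within a single port, (L) shows that they do not cross. Otherwise all their pieces are anchored. Whether they cross then depends only on which of the two comes first in each port that both meet.

If they are parallel, (M) excludes a crossing. If not, statement 2 and (W) determine all these comparisons. The comparisons therefore agree with those in a layout containing X and Y, where the two cells do not cross. ∎

### Step 2: the graph of a matched pair

For a matched pair e = {p, p\*}, define a bipartite multigraph K_e. Its vertices are the pieces of p and of p\*. For each x ∈ p, it has an edge joining the piece containing x to the piece containing x\*.

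Form K_e⁺ by adding a vertex t_p and joining it to every anchored piece of p by an edge, called a *leg*. Add t_{p\*} and its legs in the same way. Finally add an edge ε from t_p to t_{p\*}.

Mutually reversed orders on p and p\* that satisfy (L) *define* the following rotations:

- at a piece, its points in increasing order, followed by its leg if it has one;
- at t_p and at t_{p\*}, the legs in increasing order of their pieces, followed by ε.

The next claim is a variant of the lemma in [5] that the two vertex classes of a plane bipartite graph can be separated by a closed curve crossing each edge once.

**Claim B.** The rotation systems defined in this way are exactly those of the crossing-free drawings of K_e⁺.

*Proof.* Given the orders, place a point for ε and then the points of p counterclockwise around the northern hemisphere. By (L), the stars of the pieces of p, their legs and half of ε can be drawn in that hemisphere without crossings. Do the same for p\* in the southern hemisphere, whose boundary has the opposite direction. This drawing has the stated rotations.

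Conversely, take a crossing-free drawing. Enclose the star formed by t_p and its legs in a thin disk, and enclose each free piece of p in a small disk. Call ε and the edges of K_e *through edges*. Each through edge starts in one of these disks, leaves it, and meets no disk again.

If there are at least two disks, we can merge two of them by a thin band that avoids the drawing. To see this, consider the regions of the complement of the drawing and the disks, and suppose that each region touches at most one disk. The regions on both sides of a through edge touch the disk it leaves. One can pass between any two regions by crossing only through edges, because the other obstacles are disjoint disks and trees. So all regions touch the same disk. This is a contradiction, as every disk touches some region.

After merging, one disk remains, and its boundary crosses every through edge once. It contains t_p and the pieces of p, while t_{p\*} and the pieces of p\* lie outside. Order p counterclockwise along the boundary, starting after ε, and order p\* in reverse.

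On either side of the boundary, the stars of distinct pieces are disjoint. The star of an anchored piece is also joined to the crossing point of ε by a path that avoids the other stars. This gives (L). Each side contains a plane forest with the crossing points as leaves, so the rotations are those defined by the orders. ∎

### Step 3: the derived system

Define a system Ω′ as follows.

- Its points are the anchored pieces of Ω, with their colours.
- Its ports are the classes of anchored pieces that lie in the same port of Ω and have equal weight.
- Each matched pair {p, p\*} gives a ring. It lists the classes of p by decreasing weight, and then the classes of p\* by decreasing weight.
- For each component of each K_e, its set of anchored pieces is a cell.
- Suppose that some cells of Ω meet exactly the two ports p and q. By Claim A(2), these cells give one class in p and one class in q. Match these classes by X ∩ p ↦ X ∩ q.

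Empty rings and cells are omitted. By Claim A(2), every unmatched class has one element, so Ω′ is a system.

A layout λ of Ω_I orders its anchored pieces. By (M), this is an ordering λ′ of Ω′_I. We check that λ′ is a layout.

Draw the part of K_e⁺ with colours in I as in Claim B, and remove a thin open neighbourhood of ε and its two ends. What remains is a disk. By (W), the legs reach its boundary, read clockwise, in the cyclic order given by λ′. Distinct components of K_e are disjoint, so the corresponding cells do not cross.

Thus Ω′ and the layouts λ′_c satisfy the hypotheses of the theorem.

**Claim C.** If the conclusion of the theorem holds for Ω′ and the λ′_c, then it holds for Ω and the λ_c.

*Proof.* Let τ be the resulting layout of Ω′, and fix e = {p, p\*}. For a component K of K_e of colour c, the construction just given draws K and its legs in a disk, with the rotations defined by λ_c. The legs reach the boundary in the cyclic order of λ′_c, which on this cell equals that of τ.

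By Lemma 2, all components can be drawn together in one disk, with unchanged rotations and with the legs in the order τ. The legs of p are consecutive, as are those of p\*. So we can restore t_p, t_{p\*} and ε outside the disk. Claim B now gives mutually reversed orders on p and p\* that satisfy (L) and have two further properties:

- the anchored pieces are ordered as in τ;
- each anchored piece of colour c has the same linear order as in λ_c, and each free piece of colour c has the same cyclic order as in λ_c.

Do this for every matched pair. Condition (W) holds by the definition of the rings of Ω′, and (M) holds because τ is an ordering. By Claim A(3), we have a layout of Ω. Every cell is either a free piece or a concatenation of anchored pieces, so it has the required cyclic order. ∎

### Step 4: the induction

Suppose a port p has a_p anchored pieces, with s_p distinct weights. Its classes contribute a_p − s_p ≤ |p| − 1 to Φ(Ω′). Hence Φ(Ω′) ≤ Φ(Ω). If the inequality is strict, the induction hypothesis and Claim C finish the proof.

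Suppose equality holds; this includes the case Φ(Ω) = 0. Call a port *thick* if it has at least two points. Every thick port p has a_p = |p| and s_p = 1. So its points lie in distinct, pairwise parallel cells, which all meet one other port p°. That port is also thick, and (p°)° = p.

Thus p ↦ p\* and p ↦ p° are two perfect matchings on the thick ports. Their union is bipartite, so we can give the thick ports signs such that both matchings join opposite signs.

Number the colours. Sort positive ports by increasing colour and negative ports by decreasing colour, ordering the points of colour c by λ_c. This is an ordering that satisfies (M), and (L) and (W) hold trivially. By Claim A(3), it is a layout. Each cell has at most one point in each port, so its cyclic order is the same in every ordering. This proves Theorem 5. ∎

## 4. Combining solutions in a disk

Let U be a subgraph of an instance, with a distinguished set A(U) of vertices called its *attachments*. A *foot* of U is a pair (v, e), where v ∈ A(U) and e is an edge of U at v. To *detach* U, replace every attachment by a separate leaf for each of its feet.

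For i = 1, 2, define a partition πᵢ(U) of the feet. Two feet are in the same class if, after detaching, their leaves are joined by a path of shared and i-private edges. In particular, a foot whose edge is private to the other graph forms a class by itself.

Let 𝒰 be a family of edge-disjoint subgraphs with attachments, and let σ be a cyclic order of all the attachments. Choose a linear order of the feet at each attachment, and concatenate these orders along σ. The result is a *foot order* if, for each i, the classes of all the partitions πᵢ(U), U ∈ 𝒰, are pairwise noncrossing. Reversing σ does not affect whether a foot order exists.

Foot orders are exactly the layouts of the following system with two rings. Every foot h gives matched points h¹ and h², coloured by the member of 𝒰 containing h. The points hⁱ at one attachment form a port of ring i. Ring 1 is ordered by σ and ring 2 by the reverse of σ. The cells of ring i are the classes of the πᵢ(U).

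**Lemma 6.** Given σ and the partitions, with s feet in total, the existence of a foot order can be decided in O(s²) time.

*Proof.* Build an instance as follows. Join a rigid vertex, with prescribed order σ, to the attachments by shared edges. For every foot, join a new vertex to its attachment by a shared edge. For every class of πᵢ(U), add a vertex and join it by i-private edges to the vertices representing the feet in that class.

The shared graph is a tree together with isolated vertices. In a solution, reading the feet around the tree gives a foot order. Conversely, a foot order gives an embedding of the tree, outside which the i-private stars can be drawn without crossings for each i. Apply Lemma 4. ∎

Now let H be an instance and let C be a cycle that is a block of H₀. Suppose that H is the union of C and a family 𝒰 of subgraphs. Assume that these are edge-disjoint from C and from each other, and that any two share only vertices of C. Put A(U) = V(U) ∩ V(C), and let σ be the order along C.

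A *disk solution* is a solution in which C is the counterclockwise boundary of a disk that contains everything else.

**Theorem 7.** H has a disk solution if and only if

1. C ∪ U has a disk solution for every U ∈ 𝒰, and
2. every two members of 𝒰 have a foot order.

*Proof.* Take a disk solution of H. Statement 1 follows by restriction. At a vertex of C, the drawing of Hᵢ linearly orders the feet whose edges belong to Hᵢ. These two orders agree on the feet they have in common, so they extend to one linear order of all feet at that vertex.

Cutting small neighbourhoods of the vertices of C out of the disk detaches all the subgraphs. For each i, distinct classes then belong to disjoint connected graphs in the remaining disk, or are singletons. Hence we have a foot order of 𝒰, which gives statement 2.

For the converse, fix a disk solution D_U of every C ∪ U. We use induction on the number of cyclic blocks of H₀.

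**Base case: C is the only cycle of H₀.** As above, D_U gives a foot order λ_U of U. By Theorem 5, there is a foot order of all of 𝒰 in which every class of every πᵢ(U) has the same cyclic order as in λ_U.

Place the feet in this order on a circle just inside C, and join them to their attachments by noncrossing arcs. Fix i and keep the arcs of the feet whose edges belong to Hᵢ. The solution D_U provides a drawing in a disk of each component of the detached graph Uᵢ, with its feet in the required cyclic order. By Lemma 2, all these components can be drawn disjointly inside the circle. This gives a crossing-free drawing of Hᵢ.

At a vertex of U outside C, both drawings have the rotations they had in D_U. At a vertex of C, both rotations come from the same order of feet. So the drawings induce the same rotations on H₀. They also respect the rigid vertices, none of which lies on C. Lemma 3 gives a disk solution.

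**Inductive step.** Let B′ ≠ C be a cyclic block of H₀. It has at most one vertex on C, and B′ − V(C) is connected. So B′ lies in a single member U of 𝒰.

In D_U, the outer boundary of B′ is a shared cycle Z. It bounds a closed disk D_Z that contains B′ and lies in the disk bounded by C. No edge crosses Z.

Obtain U′ from U by deleting all edges drawn in D_Z and all vertices in its interior. Then add a rigid vertex z, joined by shared edges to the vertices of Z in their cyclic order. Let H′ be H with U replaced by U′.

Since B′ is a block, no remaining shared path that avoids z joins two vertices of Z. So the new edges lie on no shared cycle, and H′ is an instance. Every other cyclic block is kept whole or deleted whole, so H′₀ has fewer cyclic blocks than H₀. Drawing the star of z in D_Z gives a disk solution of C ∪ U′.

We next check statement 2 for H′. If Z meets C in a vertex v, identify the new foot (v, vz) with one of the two old feet of Z at v. The feet of U′ are then a subset of the feet of U.

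We claim that πᵢ(U′) is the restriction of πᵢ(U) to this subset. In both detached graphs, the vertices of V(Z) ∖ V(C), together with the identified foot if there is one, are connected by shared edges. A path between retained feet can enter or leave the replaced part only at these places. So such a path in either graph can be rerouted in the other, which proves the claim. Foot orders for pairs therefore restrict to foot orders for the new pairs.

By induction, H′ has a disk solution. Replace N(z) by a copy of D_Z with both of its drawings, mirrored if necessary. No rigid vertex lies on Z, and those inside D_Z may be reversed. The result is a disk solution of H. ∎

## 5. Decomposing an instance at a shared block

Let H be a connected instance, and let B be a cyclic block of H₀. We assume that B is planar, since otherwise H has no solution. In every embedding of B, every face is bounded by a cycle.

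A *bridge* of B is either an edge of H outside B with both ends in B, or a component of H − V(B) together with all edges joining it to B. Bridges are taken in the whole graph H, regardless of edge types. The attachments A(U) of a bridge U are its vertices in B. This set is nonempty. Since B is a block, no shared path in U joins two attachments.

A set A ⊆ V(B) is *cofacial* if it lies on one face in some embedding of B.

**Lemma 8.** Up to reversal, the cyclic order of a cofacial set A along a face containing it depends neither on the face nor on the embedding. Cofaciality can be tested, and this order σ(A) computed, in time linear in the size of B.

*Proof.* If a, b, c, d occur in this order on a face, then by planarity B has no disjoint paths from a to c and from b to d. So {a, c} and {b, d} cross on every cycle through these four vertices. This relation on quadruples determines a cyclic order up to reversal.

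For the test, add a vertex adjacent to exactly the vertices of A and test planarity. The rotation of the new vertex gives σ(A). ∎

If A(U) is cofacial, the *isolated bridge* Û consists of U and a new rigid vertex z_U. This vertex is joined to A(U) by shared edges and has prescribed order σ(A(U)). The new edges lie on no shared cycle, so Û is an instance.

Suppose that A ∪ A′ is cofacial, and place it on a circle in the order σ(A ∪ A′). The sets A and A′ *avoid* each other if the circle is the union of two closed arcs that share only their ends and contain A and A′ respectively.

Two bridges U and W *conflict* if all three of the following hold:

- A(U) ∪ A(W) is cofacial;
- A(U) and A(W) do not avoid each other;
- {U, W} has no foot order with respect to σ(A(U) ∪ A(W)).

By Lemma 8, this relation does not depend on an embedding of B. A bridge with only one attachment has no conflicts.

A *placement* is an embedding of B together with a face f(U) for each bridge U, such that f(U) contains A(U) and conflicting bridges receive different faces.

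**Theorem 9.** H has a solution if and only if a placement exists and every isolated bridge Û has a solution.

*Proof.* Take a solution of H. No edge crosses B, so each bridge U lies in a single face f(U) of B. A face boundary and the bridges inside it satisfy the assumptions of Section 4, and they are drawn as a disk solution. By Theorem 7, no two of these bridges conflict. So we have a placement. To solve Û, keep the drawings of U and draw the star of z_U on the other side of the boundary of f(U).

Conversely, take a placement and a solution of every Û. Let f be a face with boundary cycle C, and let f(U) = f. In the solution of Û, the closure of the complement of N(z_U) is a disk containing U. The attachments lie on its boundary in the order σ(A(U)). By Lemma 8, this is their order on C up to reversal. So C ∪ U has a disk solution, and in particular U has a foot order.

Let U and W both be assigned to f. They do not conflict, so either they have a foot order or their attachment sets avoid each other. In the second case, combine their individual foot orders. Any common attachment is an end of both arcs, and there we put the feet of U on the side of the arc containing A(U). The feet of U and of W then form complementary intervals, so this is again a foot order.

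Theorem 7 gives a disk solution for C and all bridges assigned to f. Pasting these disk solutions into the faces of B solves H. ∎

## 6. Finding a placement

**Lemma 10.** Given B with b edges, the attachment sets of its k bridges, and the list of the r conflicting pairs, the existence of a placement can be decided in O((k + r + 1)b) time.

### Facts about SPQR-trees

We use the following standard description [12]. The SPQR-tree T of B has total size O(b) and can be computed in linear time [9]. Every node has a *skeleton* whose vertices belong to B. A skeleton is a cycle (S-node), two vertices joined by at least three parallel edges (P-node), or a simple 3-connected graph (R-node).

Each edge of T corresponds to one *virtual edge* in each of the two adjacent skeletons. These two virtual edges have the same ends, called *poles*, and the two skeletons share no other vertex. No two S-nodes are adjacent, and no two P-nodes have the same vertices. The nodes containing a vertex v form a subtree T_v. Gluing the skeletons along the virtual edges and deleting those edges gives B.

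Up to reflection, the embeddings of B arise as follows. Embed each skeleton. Then, for each edge of T, choose one of the two bijections between the two faces at its virtual edge in one skeleton and the two faces at its virtual edge in the other. Any combination of bijections can be realized by reflecting skeletons. Matched faces merge.

A face f of B thus consists of one skeleton face f_μ for each node μ of a subtree T_f. Every skeleton face belongs to exactly one face of B. Moreover:

- A tree edge at μ ∈ T_f belongs to T_f if and only if its virtual edge lies on f_μ.
- A vertex v lies on f if and only if it lies on some f_μ. In that case it lies on f_μ for every μ ∈ T_f ∩ T_v.
- The poles of an edge of T_f split the boundary of f into two paths, one from each side of that tree edge.

Finally, the faces of a 3-connected plane graph are bounded by induced cycles. Two distinct faces meet in at most one vertex, or in one edge and its ends.

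### Proof of Lemma 10

Bridges with one attachment can go in any incident face, so we ignore them.

For every other bridge U, choose an inclusion-minimal subtree T_U of T that meets T_v for every v ∈ A(U). If T_U is a single node and some P-node contains A(U), choose that P-node. Pruning leaves finds T_U in O(b) time.

**Claim D.** In any embedding, a face f containing A(U) satisfies T_U ⊆ T_f.

*Proof.* Suppose first that T_U has an edge. By minimality, each leaf of T_U contains an attachment that its neighbour in T_U does not contain. So every edge of T_U separates T_u from T_v for some attachments u and v. The subtree T_f meets both, and therefore contains this edge.

Now let T_U = {μ}. The subtrees T_f and T_v, for v ∈ A(U), intersect pairwise. By the Helly property of subtrees, they have a common node ν. Suppose ν ≠ μ. Then A(U) is the pair of poles of every edge on the path from ν to μ.

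S- and R-skeletons are simple, so an inner node of this path would be a P-node with these poles. If such a P-node exists, it is μ. Hence ν is an S- or R-node adjacent to μ. The face f_ν contains both poles, so it contains the virtual edge between them. Thus μ ∈ T_f. ∎

For μ ∈ T_U, a face of the skeleton of μ is *admissible* for U if it contains all attachments of U in that skeleton and all virtual edges corresponding to edges of T_U at μ.

At an S-node, both faces are admissible. At a P- or R-node μ, call U *loose* if T_U = {μ} and A(U) is the pair of ends of a skeleton edge. If U is not loose at μ, it has at most one admissible face there:

- At an R-node, the face must contain two distinct edges, or an edge and a vertex outside it, or a set of at least two vertices that is not contained in an edge.
- At a P-node, minimality makes μ an inner node of T_U. An admissible face exists only if exactly two virtual edges are required and they are consecutive. It is then the face between them.

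**Claim E.** If U and W conflict, then T_U and T_W share a node, and U and W are not both loose there.

*Proof.* Take an embedding with a face f that contains A(U) ∪ A(W). By Claim D, both subtrees lie in T_f. If they were disjoint, some edge of T_f would separate them. Its poles would split the boundary of f into a path containing A(U) and a path containing A(W). The two sets would then avoid each other.

Suppose both bridges are loose at μ. Then f_μ contains A(W), and the two vertices of A(U) are consecutive on f_μ. The vertices of f_μ occur on f in the same cyclic order, so again the two sets avoid each other. ∎

A *local placement* consists of an embedding of each skeleton and an admissible face g_μ(U) for every U and every μ ∈ T_U, subject to two conditions.

- **(E)** If the tree edge μν belongs to T_U and T_W, then g_μ(U) = g_μ(W) if and only if g_ν(U) = g_ν(W).
- **(N)** If U and W conflict and μ ∈ T_U ∩ T_W, then g_μ(U) ≠ g_μ(W).

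A placement gives a local placement by setting g_μ(U) = f(U)_μ, which is defined by Claim D.

Conversely, take a local placement. By (E), the bijection at each tree edge μν can be chosen to match g_μ(U) with g_ν(U) for every U whose subtree contains μν. The faces g_μ(U) then merge into a single face f(U), which contains A(U). By Claim E and (N), conflicting bridges receive different faces.

It remains to decide whether a local placement exists. We do this in three steps.

**1. Embed the skeletons.** Only P-nodes involve a choice that changes the faces. At a P-node, every non-loose bridge whose subtree contains the node must require exactly two edges, and these must be consecutive. Regard the required pairs as a simple graph on the skeleton's edges. A suitable cyclic order exists exactly if this graph is a disjoint union of paths or a spanning cycle. Reject if there is no suitable order, and otherwise choose any.

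This choice loses nothing. In every suitable order, two non-loose bridges use the same face exactly when they require the same pair. The number of faces is fixed, and loose bridges may use any face. So the faces for two suitable orders correspond by a bijection that preserves admissibility. Conditions (E) and (N) only compare faces of the same skeleton for equality, so they are preserved too.

**2. Choose faces at P- and R-nodes.** The faces of non-loose bridges are now forced. Reject if one of them does not exist, or if two forced faces violate (N).

A loose bridge occurs in no condition (E). By Claim E, all its conflicts are with bridges whose face at its node is forced. Give it any admissible face that none of those bridges uses, and reject if there is none.

**3. Choose faces at S-nodes.** Represent each choice g_μ(U) by a variable x_{U,μ} over GF(2). Condition (N) becomes x_{U,μ} + x_{W,μ} = 1.

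For a tree edge μν that lies in some subtree T_W, fix one such bridge W. Only two faces are incident with the virtual edge at either end, so it suffices to impose (E) between W and each other bridge U using this edge. At most one of μ and ν is an S-node. Each such condition is therefore either a check on forced faces or an equation of the form x_{U,μ} + x_{W,μ} = constant.

There are O((k + r)b) variables and conditions. Equations of this form are solved in linear time by graph search. Computing the admissible faces takes O(b) time per bridge. This proves Lemma 10. ∎

## 7. The algorithm: proof of Theorem 1

Reject if G₁ or G₂ is not planar. The union graph then has m = O(n) edges. Its components can be drawn in disjoint disks, so we treat them separately. For a connected instance H, proceed as follows.

1. If H₀ is a forest, decide H by Lemma 4.
2. Otherwise choose a cyclic block B of H₀ and compute its bridges and their partitions π₁, π₂. Reject if B is not planar or some attachment set is not cofacial.
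3. For every two bridges with at least two attachments each, decide whether they conflict, using Lemmas 8 and 6.
4. Reject if there is no placement (Lemma 10).
5. Decide every isolated bridge Û recursively. Accept if and only if all of them are solvable.

**Termination and correctness.** Every cyclic block of H₀ other than B lies in exactly one bridge, and the new stars create no shared cycles. So the remaining cyclic blocks are partitioned among the recursive calls. Consequently, at most m calls go beyond step 1; we call these *internal*. Correctness follows by induction from Theorem 9.

**Sizes.** Each Û is connected and has |E(U)| + |A(U)| edges. Since |A(U)| ≤ |V(B)| ≤ |E(B)|, no instance has more than m edges. Since |A(U)| ≤ 2|E(U)|, the children of one call have at most 3m edges in total.

**Work not involving pairs.** In one internal call, step 2 takes O(m²) time. So does step 4, apart from O(m) time per conflicting pair, which we count below. The children that are decided by step 1 take O(m²) time together. Over all internal calls, this is O(m³).

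**Work involving pairs.** For a connected instance H, let β(H) = |E(H)| − |V(H)| + 1 be its cycle rank. For a bridge U put

β_U = β(Û) = |E(U)| − |V(U) ∖ A(U)|.

Summing over the bridges gives Σ_U β_U = β(H) − β(B) ≤ β(H).

A bridge has at most β_U + 1 feet. This is clear for a single edge, and otherwise follows because U − A(U) is connected. A bridge with at least two attachments therefore has β_U ≥ 1 and at most 2β_U feet.

The work for a pair U, W in steps 3 and 4 is thus

O(m + (β_U + β_W)²) = O(m β_U β_W),

where we used β_U + β_W ≤ m and β_U + β_W ≤ 2β_U β_W. Within one call,

Σ_{\{U,W\}} β_U β_W ≤ ½ ( β(H)² − Σ_U β(Û)² ).

The right-hand sides telescope over the recursion tree to at most m²/2. So all pairs together cost O(m³).

The total running time is O(m³) = O(n³). ∎
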